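\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pmo}{\{\pm1\}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{definition}{Definition}

\title{Almost linear sample spaces for concentration bounds and halfspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gopalan, Kane and Meka derandomized the Chernoff bound and fooled signed
majorities over $\pmo^n$, with error $\eps$, from $\tilde O(\log(n/\eps))$
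random bits. They later reached seed-length
$O(\log(n/\eps)(\log\log(n/\eps))^2)$ for all halfspaces. We construct an
explicit generator for all halfspaces whose seed-length, for
$\eps\le1/\log n$, is
\[ \log_2 n+O(\log(1/\eps)\cdot\log\log n). \]
This bound has two main features.
\begin{itemize}
\item The coefficient of $\log_2 n$ is $1$, which is optimal already for the
Chernoff bound and for signed majorities. The sample space has size
$n^{1+o(1)}$ whenever $\log(1/\eps)=o(\log n/\log\log n)$.
\item The factor multiplying $\log(1/\eps)$ does not grow as $\eps$ decreases.
In fact it shrinks: error $2^{-\gamma n}$ costs
$O(\gamma n\log\log(1/\gamma))$ bits.
\end{itemize}
The main tool is a dimension reduction step, built from Hadamard rows and
extractors, that passes from $n$ variables to $m$ variables at a cost of little
more than $\log_2(n/m)$ random bits.
\end{abstract}

\section{Introduction}

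A pseudorandom generator with seed-length $r$ replaces the $2^n$ outcomes of $n$
coin tosses by a sample space of $2^r$ points. Against arbitrary efficient
tests, good generators are known only under unproven hardness assumptions.
Unconditional work has therefore concentrated on simple classes of tests, where
one hopes for an explicit sample space about as small as a random one.

A basic class of this kind is that of \emph{halfspaces}, the functions
$x\mapsto\mathrm{sgn}(\ip wx-\theta)$ on $\pmo^n$. Their VC dimension is $n+1$,
so a random set of $O(n/\eps^2)$ points fools all of them with error $\eps$.
With logarithms to base $2$, as everywhere in this paper, the target seed-length
is thus
\begin{equation}\label{eq:target}
\log n+2\log(1/\eps)+O(1).
\end{equation}
Meka and Zuckerman \cite{MZ13} achieved $O(\log n+\log^2(1/\eps))$. Gopalan,
Kane and Meka \cite{GKM14} achieved $\tilde O(\log(n/\eps))$ in two special
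cases: the Chernoff bound, and \emph{signed majorities}, which are the
halfspaces with $w\in\{-1,0,1\}^n$. In \cite{GKM15} they extended this to all
halfspaces, with seed-length $O(\log(n/\eps)(\log\log(n/\eps))^2)$.

We address two gaps between these bounds and \eqref{eq:target}. The first is the
constant in front of $\log n$. This constant is the exponent in the size of the
sample space, and so in the slowdown of any algorithm that enumerates it. The
second is the factor multiplying $\log(1/\eps)$, which in these bounds grows as
the error decreases.

\subsection{Our results}

A generator $\G:\zo^r\to\pmo^n$ is \emph{explicit} if it runs in time
$\poly(n)$. Let $X$ be uniform in $\pmo^n$ and let $y$ be a uniform seed.

\begin{definition}
The generator $\G$ $\eps$-fools a class of functions $f:\pmo^n\to\mathbb C$ if
$|\E f(\G(y))-\E f(X)|\le\eps$ for every $f$ in the class. A halfspace is
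identified here with its indicator function.
\end{definition}

In all our results $n\ge4$ and $0<\eps<1/2$, and the seed-length is
\begin{equation}\label{eq:seed}
r=\log n+O\big(\ell\cdot\log\log(4+n/\ell)\big),
\qquad\text{where }\ \ell=\log\frac{\log n}{\eps}.
\end{equation}

\subsubsection*{Fooling halfspaces and signed majorities}

\begin{thm}\label{thm:half}
There is an explicit generator with seed-length \eqref{eq:seed} that
$\eps$-fools all halfspaces over $\pmo^n$, and in particular all signed
majorities.
\end{thm}

For constant error the sample space has $n\cdot2^{O((\log\log n)^2)}$ points.
More generally, $r=(1+o(1))\log n$ as long as
$\log(1/\eps)=o(\log n/\log\log n)$. To our knowledge no explicit sample space
of size $n^{1+o(1)}$ was known, even for signed majorities and constant error.
At the other extreme, for $\eps=2^{-\sqrt n}$ we get $r=O(\sqrt n\log\log n)$,
where \cite{GKM15} gives $O(\sqrt n\log^2n)$. For $\eps=2^{-\gamma n}$ with
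$(\log n)/n\le\gamma\le1/4$ we get $r=O(\gamma n\log\log(1/\gamma))$.

As in \cite{GKM14,GKM15}, we go through the Fourier transform. A \emph{Fourier
shape} over $\pmo^n$ is a product $\prod_jf_j(x_j)$ of complex-valued functions
with $|f_j|\le1$.

\begin{thm}\label{thm:shapes}
There is an explicit generator with seed-length \eqref{eq:seed} that
$\eps$-fools all Fourier shapes over $\pmo^n$.
\end{thm}

\subsubsection*{Derandomized Chernoff bounds}

Apply Theorem~\ref{thm:half} with error $\eps/2$ to each of the two tails.
Hoeffding's inequality then gives the following.

\begin{thm}\label{thm:chernoff}
There is an explicit generator $\G$ with seed-length \eqref{eq:seed} such that
for every unit vector $w\in\R^n$ and every $t\ge0$,
\[ \Pr_y\big[\,|\ip w{\G(y)}|>t\,\big]\le2e^{-t^2/2}+\eps. \]
\end{thm}

The leading term in \eqref{eq:seed} cannot be lowered for halfspaces, for signed
majorities or for the Chernoff bound.

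\begin{prop}\label{prop:lower}
Let $\eps\le1/8$. A generator needs $r\ge\log n$ to $\eps$-fool halfspaces,
$r\ge\log n-\log\log(2n+1)$ to $\eps$-fool signed majorities, and
$r\ge\log n-6$ to satisfy the tail bound of Theorem~\ref{thm:chernoff}.
\end{prop}

We do not reach \eqref{eq:target}. For $\eps=1/\poly(n)$ our seed-length is
$O(\log n\log\log n)$, and we do not know how to get $O(\log n)$ there. Also,
\cite{GKM14} fools the sum $\ip vx$, for $v\in\{-1,0,1\}^n$, in statistical
distance. Theorem~\ref{thm:shapes} with error $\eps/n$ and Plancherel's identity
give this stronger guarantee with $O(\log(n/\eps)\log\log n)$ bits, but not with
leading coefficient $1$.

\subsection{Other related work}

Diakonikolas et al.\ \cite{DGJSV10} showed that bounded independence fools
halfspaces, and Rabani and Shpilka \cite{RS10} built hitting sets of polynomial
size. Lee \cite{Lee19} gave generators for products whose factors read several
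bits each. For spherical caps, Kothari and Meka \cite{KM15} obtained seed-length
$O(\log n+\log(1/\eps)\log\log(1/\eps))$.

Almost linear size was previously achieved on the sphere. Indyk \cite{Ind07}
combined uncertainty principles with extractors to embed $\ell_2^n$ into
$\ell_1$ in dimension $n^{1+o(1)}$; see also Fawzi, Hayden and Sen \cite{FHS13}.
Karnin, Rabani and Shpilka \cite{KRS12} built on this embedding to fool
spherical caps with error $o(1)$. Our pairing of Hadamard matrices with
extractors comes from this line of work. Those constructions produce real
vectors and control Euclidean norms. We must produce sign vectors, and we must
also handle tests such as parities, which norms do not see.

\subsection{Overview of our constructions}

We use iterated dimension reduction \cite{KMN11,CRSW13,GMRTV12}, in the form
given to it in \cite{GKM14}. One step hashes the variables into buckets, fixes
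the relative signs inside each bucket, and leaves one free sign per bucket. It
must preserve the mean of $\exp(\ii\ip ux)$ for every $u$. Following
\cite{GKM15}, the analysis depends on whether the total variance, essentially
$\|u\|_2^2$, is large or small. We design two such steps.

\subsubsection*{A step that wastes almost no seed}

The first step divides the dimension by about $b=n^{\Omega(1)}$ and uses
$\log b+O(\ell)$ bits. The main terms then telescope to $\log n$. This budget
rules out the usual moment arguments, since even $4$-wise independence on $b$
signs costs about $2\log b$ bits.

We split the variables into blocks of size $b$ and sign each block by a row of
the $b\times b$ Hadamard matrix. All the row indices are shifts of a single
random index, and the shifts are supplied by an extractor. The resulting sampler
has \emph{relative} error $\eta$ at an extra cost of only
$O(\log(\log(n)/\eta))$ bits. It takes care of the blocks in which all
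coefficients are small, while a lossless expander keeps the large coefficients
apart.

For large variance we cannot afford a separate generator. Instead the row index
is used a second time, to choose one variable in each block that keeps a free
sign of its own. If the variance is large, these variables alone force the mean
close to zero. If it is small, they hardly matter.

\subsubsection*{A step with very small error}

Once the dimension is at most $2^L$, where $L=O(\ell)$, we switch to a step with
error $2^{-L}$ and seed-length $O(L)$. It reduces the dimension from $KL$ to
$K^{0.99}L$, and keeps working until $K$ is a constant. This is why the overhead
does not grow with $1/\eps$. When $K$ is small we can spend only $O(\log K)$
bits on a hash value, so each variable finds its bucket by one step on an
expander.

\subsubsection*{From Fourier transforms to halfspaces}

The reduction in \cite{GKM15} loses a factor $\poly(n)$ in the error, which
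would destroy the leading coefficient. We show that $|\ip wX-\theta|$ usually
lies in one of only $\poly(1/\eps)+O(\log n)$ dyadic ranges, and we lose only
this factor.

\section{Preliminaries}\label{sec:prelims}

We use the following notation and elementary estimates.
\begin{itemize}
\item For $u\in\R^n$, the \emph{character} $\phi_u$ is
$\phi_u(x)=\exp(\ii\ip ux)$. Its mean is $\mu(u)=\E\phi_u(X)=\prod_j\cos u_j$.
\item For a nonnegative vector $a$, let
$\Sym_p(a)=\sum_{|I|=p}\prod_{i\in I}a_i$. Then
$\Sym_p(a)\le\|a\|_1^p/p!\le(e\|a\|_1/p)^p$.
\item For numbers of modulus at most $1$ we have
$|\prod a_i-\prod b_i|\le\sum|a_i-b_i|$.
\item For $|a|\le\pi/2$,
\begin{equation}\label{eq:cos1}
0\le\cos a\le e^{-a^2/2}\le1-a^2/4.
\end{equation}
For all real $a$ and $a'$,
\begin{equation}\label{eq:cos2}
|\cos a-e^{-a^2/2}|\le a^4,\qquad|\cos(a+a')-\cos a|\le|a||a'|+|a'|^2.
\end{equation}
\item A string is $d$-wise independent if any $d$ of its symbols are independent
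and uniform. The letters $c,C,C_1,C_2$ denote absolute constants.
\end{itemize}

\begin{definition}
A \emph{reduction} from $n$ to $m$ is a pair $(h,\xi)$, computed from a random
seed, where $h:[n]\to[m]$ and $\xi\in\pmo^n$. It sends $u\in\R^n$ to the vector
$u'\in\R^m$ with $u'_i=\sum_{j:h(j)=i}\xi_ju_j$. It has \emph{error} $\delta$ if
$|\E\mu(u')-\mu(u)|\le\delta$ for all $u$. The fibers of $h$ are called
\emph{buckets}.
\end{definition}

If $x_j=\xi_jz_{h(j)}$, then $\phi_u(x)=\phi_{u'}(z)$. Hence, if $z\in\pmo^m$ is
independent of $(h,\xi)$ and $\delta'$-fools characters, then $x$
$(\delta+\delta')$-fools characters. So reductions can be chained, and their
errors and seed-lengths add.

Adding $\pi$ to one coordinate of $u$ negates both $\mu(u)$ and $\mu(u')$. When
analyzing a reduction we therefore always assume $u\in[-\pi/2,\pi/2]^n$, and we
write $V=\|u\|_2^2$. By \eqref{eq:cos1}, $0\le\mu(u)\le e^{-V/2}$.

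\subsection{Basic results}

We first quote three known results. The first is due to Guruswami, Umans and
Vadhan \cite{GUV09}; for the strong form of the extractor see also \cite{FHS13}.

\begin{thm}\label{thm:guv}
Let $0<\eta<1/2$.
\begin{enumerate}
\item[(i)] For all $K\le n$ there is an explicit map $\Gamma:[n]\times[D]\to[M]$,
where $D=\poly(\log(n)/\eta)$ is a power of two and $M\le D^2K^2$, such that
$|\Gamma(S\times[D])|\ge(1-\eta)D|S|$ whenever $|S|\le K$. In particular,
$\E_{y\in[D]}|\Gamma(S,y)|\ge(1-\eta)|S|$ for such $S$.
\item[(ii)] If $C\log(a/\eta)\le k\le a/3$, there is an explicit map
$\Ext:\zo^a\times\zo^d\to\F_2^k$ with $d=O(\log(a/\eta))$ and the following
property. If $Z\in\zo^a$ takes no value with probability above $2^{-3k}$, then
the statistical distance of $\Ext(Z,y)$ from uniform, averaged over
$y\in\zo^d$, is at most $\eta$.
\end{enumerate}
\end{thm}

\begin{fact}[Powers of the Margulis--Gabber--Galil graph; see \cite{HLW06}]
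\label{fact:exp}
For every perfect square $k$ and every $0<\lambda<1/2$ there is an explicit
regular multigraph on $k$ vertices whose degree is a power of two bounded by
$\poly(1/\lambda)$, and whose random walk matrix has all nontrivial eigenvalues
in $[-\lambda,\lambda]$.
\end{fact}

\begin{fact}[\cite{BR94}]\label{fact:br}
Let $d\ge4$ be even. Let $Z$ be a sum of $[0,1]$-valued random variables, any
$d$ of which are independent. Then
$\Pr[|Z-\E Z|\ge A]\le8\big((d\,\E Z+d^2)/A^2\big)^{d/2}$.
\end{fact}

The next three lemmas are proved in Appendix~\ref{sec:app}. The first combines
small-bias spaces \cite{NN93} with an argument of Alon, Goldreich and Mansour
\cite{AGM03}.

\begin{lem}\label{lem:almost}
Let $Q\ge2$ be a power of two, $d\le n$ and $0<\gamma<1$. From
$O(\log(n/\gamma)+d\log(Qn/d))$ bits one can explicitly sample a string in
$[Q]^n$ whose law is within statistical distance $\gamma$ of a $d$-wise
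independent law.
\end{lem}

The other two rest on the decomposition used by Forbes and Kelley \cite{FK18}.
A related bound for products appears in \cite{GKM15}.

\begin{lem}\label{lem:trunc}
Let $Y_1,\dots,Y_k$ be complex random variables and $\mu_1,\dots,\mu_k$ complex
numbers, all of modulus at most $1$. Let $\sigma_1^2,\dots,\sigma_k^2\ge0$ and
$p\ge1$. Put $D_I=\prod_{i\in I}(Y_i-\mu_i)$ and
\[ \gamma=\sum_{|I|,|J|\le p}
\Big|\E\big[D_I\overline{D_J}\big]-\mathbf 1_{I=J}\prod_{i\in I}\sigma_i^2\Big|. \]
Then
$\big|\E\prod_iY_i-\prod_i\mu_i\big|
\le\gamma+\sqrt{k\,(\Sym_p(\sigma_1^2,\dots,\sigma_k^2)+\gamma)}$.
\end{lem}

\begin{lem}\label{lem:dwise}
If $\xi\in\pmo^n$ is $2d$-wise independent, then for all $u\in\R^n$,
\[ |\E\phi_u(\xi)-\mu(u)|\le\sqrt{n\,\Sym_d(u_1^2,\dots,u_n^2)}. \]
\end{lem}

\section{Reducing the dimension with almost no waste}\label{sec:A}

This section proves the following proposition, which is the source of the
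coefficient $1$.

\begin{prop}\label{prop:A}
There is a constant $C_1\ge1$ such that the following holds. If $0<\delta<1/2$,
$n\ge2$ and $n\ge(\log(n)/\delta)^{C_1}$, then there is an explicit reduction
from $n$ to some $m\le n^{0.99}$ with error $\delta$ and seed-length
$\log(n/m)+O(\log(\log(n)/\delta))$.
\end{prop}

\subsection{The reduction}

Let $\eta=(c\delta)^4$ for a small constant $c$. Let
$k=\lfloor(\log n)/30\rfloor$ and $b=2^k$. Take $\Gamma$ from
Theorem~\ref{thm:guv}(i) with $K=b^{13}$, and $\Ext$ from
Theorem~\ref{thm:guv}(ii) with $a=\lceil\log n\rceil$. If $C_1$ is large enough,
then the hypothesis of (ii) holds, $b\ge1/\eta$ and $b\ge D$. In particular
$M\le b^{28}\le n/b$.

The seed consists of independent uniform $y\in[D]$, $y'\in\zo^d$ and
$s\in\F_2^k$.
\begin{enumerate}
\item Cut each fiber of $\Gamma(\cdot,y)$ into \emph{blocks} of size $b$, with
at most one shorter block per fiber. There are at most $n/b+M\le2n/b$ blocks.
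Name them by distinct strings in $\zo^a$, and give the coordinates $j$ of each
block distinct labels $\lambda_j\in\F_2^k$. All of this depends only on $y$.
\item For each block $B$ put $s_B=s+\Ext(B,y')$. For $j\in B$ put
$\xi_j=(-1)^{\ip{\lambda_j}{s_B}}$.
\item Call $j\in B$ \emph{private} if $\lambda_j=s_B$. Each block gives two
buckets: one holds its private coordinate, if there is one, and the other holds
the rest.
\end{enumerate}
This is a reduction to $m=\lfloor4n/b\rfloor\le n^{0.99}$. Since
$k\le\log(n/m)+2$, its seed-length $k+\log D+d$ is as claimed. It remains to
bound the error.

Fix $u$. For a block $B$ and $t\in\F_2^k$ let
\[ V_B=\sum_{j\in B}u_j^2,\qquad
S_B(t)=\sum_{j\in B}(-1)^{\ip{\lambda_j}t}u_j, \]
and let $P_B(t)$ be the term of this sum with $\lambda_j=t$, or $0$ if there is
none. We abbreviate $S_B=S_B(s_B)$ and $P_B=P_B(s_B)$. Then
\[ \mu(u')=\prod_Bg_B,\qquad g_B=\cos(S_B-P_B)\cos P_B. \]
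For fixed $y$ each $s_B$ is uniform. So, by the orthogonality of Hadamard rows,
\begin{equation}\label{eq:second}
\E_{s,y'}S_B^2=V_B,\qquad\E_{s,y'}P_B^2=V_B/b.
\end{equation}
The only fact we need about the joint law of the $s_B$ is the following.

\begin{lem}\label{lem:sampler}
Fix $y$. Let $\psi_B:\F_2^k\to[0,\beta]$ be arbitrary functions, one per block,
and let $\Psi=\sum_B\E_t\psi_B(t)$. Then
\[ \E_{s,y'}\Big|\sum_B\psi_B(s_B)-\Psi\Big|\le2\eta\Psi+2b^3\beta. \]
\end{lem}

\begin{proof}
Let $W_t=\sum_B\psi_B(t)$, so that $\Psi=\sum_tW_t/b$. Discard the $t$ with
$W_t=0$. Let $Z_t$ be a random block that equals $B$ with probability
$\psi_B(t)/W_t$, and let $\nu_{t,y'}$ be the law of $\Ext(Z_t,y')$. Since
$s_B=t$ exactly when $\Ext(B,y')=s+t$,
\[ \sum_B\psi_B(s_B)-\Psi=\sum_tW_t\big(\nu_{t,y'}(s+t)-1/b\big). \]
The average of $|\nu_{t,y'}(s+t)-1/b|$ over $s$ is $2/b$ times the statistical
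distance of $\nu_{t,y'}$ from uniform. If $W_t\ge b^3\beta$, then $Z_t$ takes no
value with probability above $b^{-3}$, so the $t$-th term has expected absolute
value at most $2\eta W_t/b$. Otherwise its expected absolute value is at most
$2W_t/b\le2b^2\beta$. Summing over the at most $b$ values of $t$ proves the
lemma.
\end{proof}

\subsection{Analysis for large variance}

\begin{lem}\label{lem:Alarge}
If $V\ge b^5$, then $|\E\mu(u')-\mu(u)|=O(\eta)$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:sampler} with $\psi_B(t)=P_B(t)^2$ and $\beta=3$. Here
$\Psi=V/b\ge b^4$, so the expected deviation is at most
$2\eta\Psi+6b^3\le8\eta\Psi$. By Markov's inequality, $\sum_BP_B^2\ge b^4/2$
except with probability $16\eta$. In that event \eqref{eq:cos1} gives
$|\mu(u')|\le\prod_B\cos P_B\le e^{-b^4/4}=O(\eta)$. Also
$\mu(u)\le e^{-V/2}=O(\eta)$.
\end{proof}

\subsection{Analysis for small variance}

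Now let $V<b^5$. Fix an ordering of the coordinates by decreasing $|u_j|$. Call
a block \emph{heavy} if it contains a coordinate with $u_j^2>b^{-6}$, and
\emph{light} otherwise. In a light block, $S_B(t)^2\le b^{-4}$ for every $t$.
The \emph{leader} $j(B)$ of a heavy block is its first coordinate in the
ordering. Put
\[ R_B=V_B-u_{j(B)}^2,\qquad R=\sum_{B\text{ heavy}}R_B. \]
We first show that little is lost by ignoring everything in the heavy blocks
except their leaders.

\begin{lem}\label{lem:R}
$\E_yR\le2\eta V$.
\end{lem}

\begin{proof}
There are at most $b^6V$ heavy blocks. Hence the coordinates with
$u_j^2\le b^{-8}$ contribute at most $b^6V\cdot b\cdot b^{-8}\le\eta V$ to $R$.

The other coordinates form a prefix $H$ of the ordering, and
$|H|\le b^8V\le b^{13}$. Call $j$ \emph{repeated} if $\Gamma(j,y)=\Gamma(j',y)$
for some earlier $j'$. A coordinate that contributes to $R$ shares a fiber with
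its leader, so it is repeated. A prefix $S\subseteq H$ contains exactly
$|S|-|\Gamma(S,y)|$ repeated coordinates, which is at most $\eta|S|$ in
expectation. The vector $(u_j^2)_{j\in H}$ is a nonnegative combination of
indicators of such prefixes. So the expected sum of $u_j^2$ over repeated
$j\in H$ is at most $\eta V$.
\end{proof}

We compare $g_B$ with the simpler quantity
\[ f_B=\begin{cases}\cos u_{j(B)}&\text{if $B$ is heavy,}\\
\exp(-S_B^2/2)&\text{if $B$ is light.}\end{cases} \]
The errors are collected in $\Delta=\Delta_1+\Delta_2+R$, where
\[ \Delta_1=\sum_B|g_B-f_B|,\qquad
\Delta_2=\Big|\sum_{B\text{ light}}(S_B^2-V_B)\Big|. \]

\begin{lem}\label{lem:Delta}
$\E\Delta=O(\sqrt\eta)\cdot(V+1)$.
\end{lem}

\begin{proof}
Fix $y$. Apply Lemma~\ref{lem:sampler} with $\psi_B(t)=S_B(t)^2$ on light
blocks, $\psi_B=0$ on heavy blocks, and $\beta=b^{-4}$. This gives
$\E\Delta_2\le2\eta V+2\eta$.

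We turn to $\Delta_1$. By the addition formula,
\[ |g_B-\cos S_B|=|\sin(S_B-P_B)\sin P_B|\le|S_B||P_B|+P_B^2. \]
By \eqref{eq:second} and Cauchy--Schwarz, this has mean at most
$2V_B/\sqrt b\le2\sqrt\eta\,V_B$. If $B$ is light, then \eqref{eq:cos2} gives
$|\cos S_B-f_B|\le S_B^4\le b^{-4}S_B^2$, which has mean at most $\eta V_B$. If
$B$ is heavy, separate the leader's term and write $S_B=\pm u_{j(B)}+S'_B$. By
orthogonality $\E(S'_B)^2=R_B$, so \eqref{eq:cos2} gives
$\E|\cos S_B-f_B|\le\sqrt{V_BR_B}+R_B$. Summing over blocks,
\[ \E_{s,y'}\Delta_1\le2\sqrt\eta\,V+\eta V+\sqrt{VR}+R. \]
Now average over $y$, using Lemma~\ref{lem:R} and the concavity of the square
root.
\end{proof}

\begin{lem}\label{lem:det}
For every seed, $|\mu(u')-\mu(u)|\le\Delta+\eta V$ and
$|\mu(u')|\le\exp(\Delta-V/4)$.
\end{lem}

\begin{proof}
We have $|\mu(u')-\prod_Bf_B|\le\Delta_1$. Replacing
$\sum_{B\text{ light}}S_B^2$ by $\sum_{B\text{ light}}V_B$ in the exponent of
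$\prod_Bf_B$ changes that product by at most $\Delta_2$. The result is a product
over coordinates, whose $j$-th factor is $e^{-u_j^2/2}$ if $j$ is in a light
block, $\cos u_j$ if $j$ is a leader, and $1$ otherwise. By \eqref{eq:cos2} it
differs from $\prod_j\cos u_j$ by at most $b^{-6}V+R$. This proves the first
bound.

For the second, note that $|g_B|\le\exp(|g_B|-1)\le\exp(|g_B-f_B|-(1-f_B))$.
By \eqref{eq:cos1},
\[ \sum_B(1-f_B)\ge\frac14\sum_{B\text{ heavy}}u_{j(B)}^2
+\frac14\sum_{B\text{ light}}S_B^2\ge\frac{V-R-\Delta_2}4. \]
Multiplying the bounds on $|g_B|$ over all blocks finishes the proof.
\end{proof}

\subsection{Combined analysis}

\begin{proof}[Proof of Proposition~\ref{prop:A}]
We show that the error is $O(\eta^{1/4})$, which is at most $\delta$ when $c$ is
small. For $V\ge b^5$ this is Lemma~\ref{lem:Alarge}. For $V\le\eta^{-1/4}$ it
follows from Lemma~\ref{lem:Delta} and the first bound of Lemma~\ref{lem:det}.

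Suppose $\eta^{-1/4}<V<b^5$. By Lemma~\ref{lem:Delta} and Markov's inequality,
$\Delta\le V/8$ except with probability $O(\sqrt\eta)$. The second bound of
Lemma~\ref{lem:det} gives
$\E|\mu(u')|\le e^{-V/8}+O(\sqrt\eta)=O(\eta^{1/4})$. Finally,
$\mu(u)\le e^{-V/2}=O(\eta^{1/4})$.
\end{proof}

\section{Reducing the dimension with very small error}\label{sec:B}

Proposition~\ref{prop:A} stops applying when the dimension is polynomial in
$1/\delta$. The next proposition continues from there down to dimension
$O(\log(1/\delta))$.

\begin{prop}\label{prop:B}
There is a constant $C_2\ge2$ such that the following holds. If $n\ge2$,
$L\ge\log n$ and $K=n/L\ge C_2$, then there is an explicit reduction from $n$ to
some $m\le K^{0.99}L$ with error $2^{-L}$ and seed-length $O(L)$.
\end{prop}

\subsection{The reduction}

Let $q$ be the largest power of two with $q^{16}\le K$. By taking $C_2$ large we
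may assume that $q$ and $L$ exceed any given constant; in particular
$K\le q^{17}$. Put $p=\lceil L/\log q\rceil$ and $d=30p$, and let $k$ be the
power of four with $n/(4q)<k\le n/q$. Since $16\log q\le L$, we have
\begin{equation}\label{eq:params}
p\le L\le pq,\qquad p\log q\le2L,\qquad n\le2^L\le q^p,\qquad n/p\le q^{18}.
\end{equation}
Take the graph of Fact~\ref{fact:exp} on $k$ vertices with $\lambda=q^{-7}$. Its
degree is $Q=q^{O(1)}$.

We use three mutually independent strings: $d$-wise independent strings
$t\in[q]^{\lceil n/q\rceil}$ and $a\in[Q]^n$, and a $2d$-wise independent string
of signs $\xi\in\pmo^n$. The buckets are defined as follows.
\begin{enumerate}
\item Cut $[n]$ into consecutive groups of size $q$, the last possibly shorter.
The $t_i$-th coordinate of the $i$-th group, if it exists, is \emph{private} and
gets a bucket of its own.
\item There is one further bucket for each vertex of the graph. A coordinate $j$
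that is not private goes to the $a_j$-th neighbor of the vertex $j\bmod k$.
\end{enumerate}
This is a reduction to $m=\lceil n/q\rceil+k\le3n/q\le K^{0.99}L$.

By Lemma~\ref{lem:almost} and \eqref{eq:params}, $O(L)$ bits suffice to sample
each of the three strings to within statistical distance $2^{-2L}$ of a law with
the required independence. This changes the error by $O(2^{-2L})$. So it is
enough to prove that the error is $O(2^{-2L})$ when the independence is exact,
which we now assume.

\subsection{Analysis for large variance}

\begin{lem}\label{lem:Blarge}
If $V>q^2L$, then $|\E\mu(u')-\mu(u)|=O(2^{-2L})$.
\end{lem}

\begin{proof}
Let $Z=\frac13\sum_{j\text{ private}}u_j^2$. This is a sum of $[0,1]$-valued
variables, one per group, any $d$ of which are independent. Its mean is
$V/(3q)\ge qL/3\ge d$. By Fact~\ref{fact:br},
\[ \Pr[Z\le\E Z/2]\le8(8d/\E Z)^{d/2}\le8(720/q)^{15p}\le q^{-2p}\le2^{-2L}. \]
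Outside this event the private buckets give
$|\mu(u')|\le e^{-3Z/2}\le e^{-qL/4}$. Also $\mu(u)\le e^{-q^2L/2}$.
\end{proof}

\subsection{Analysis for small variance}

Let $V\le q^2L$ and fix $t$. The private coordinates contribute the same factor,
of modulus at most $1$, to $\mu(u')$ and to $\mu(u)$. We may therefore set them
to zero in $u$. A zero coordinate has no effect wherever it is sent, so we may
also assume that $h(j)$ is the $a_j$-th neighbor of $j\bmod k$ for every $j$.

Let $w_i=\sum_ju_j^2\Pr[h(j)=i]$ be the expected load of bucket $i\in[k]$. The
expander is used only in the next lemma.

\begin{lem}\label{lem:load}
$\|w\|_2^2\le pq^{-9}$. Hence $\sum_{i\in I}w_i\le pq^{-4}$ whenever $|I|\le2p$.
\end{lem}

\begin{proof}
Let $v_i$ be the sum of $u_j^2$ over $j\equiv i\pmod k$. Then $\|v\|_1=V$ and
$\|v\|_\infty\le4q\cdot\pi^2/4\le10q$. The vector $w$ is obtained from $v$ by
one step of the random walk. Therefore
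\[ \|w\|_2^2\le\frac{V^2}k+q^{-14}\|v\|_2^2
\le\frac{4q^5L}K+10q^{-11}L\le q^{-10}L\le pq^{-9}. \]
The second claim follows by Cauchy--Schwarz.
\end{proof}

For fixed $h$, regard $Y_i=\cos u'_i$ as a function of $\xi$. Let $\mu_i$ and
$\sigma_i^2$ be the mean and variance that $Y_i$ would have if $\xi$ were
uniform. Then $\prod_iY_i=\mu(u')$ and $\prod_i\mu_i=\mu(u)$. We will apply
Lemma~\ref{lem:trunc} to these variables, with the expectation over our
$2d$-wise independent $\xi$. Both quantities in that lemma depend on $h$, and we
bound their averages.

\begin{lem}\label{lem:sym}
$\E_h\Sym_p(\sigma_1^2,\dots,\sigma_k^2)\le q^{-8p}$.
\end{lem}

\begin{proof}
The function $Y_i$ is the even part of
$\prod_{h(j)=i}(\cos u_j+\ii\xi_j\sin u_j)$. Form a random subset of bucket $i$
by including each $j$ independently with probability $\sin^2u_j$. By Parseval,
$\sigma_i^2$ is the probability that this subset has even nonzero size. By a
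union bound over pairs,
\[ \sigma_i^2\le\sum_{j<j'}u_j^2u_{j'}^2\,\mathbf 1[h(j)=h(j')=i]. \]
Multiply these bounds over a set $I$ of $p$ buckets. A term that uses some
coordinate twice vanishes, since a coordinate lies in only one bucket. Every
other term involves $2p\le d$ independent hash values. Thus
$\E_h\prod_{i\in I}\sigma_i^2\le\prod_{i\in I}w_i^2$. The sum over $I$ is at
most $(e\|w\|_2^2/p)^p\le q^{-8p}$.
\end{proof}

\begin{lem}\label{lem:gamma}
The quantity $\gamma$ of Lemma~\ref{lem:trunc} satisfies
$\E_h\gamma\le q^{-22p}$.
\end{lem}

\begin{proof}
Fix $I,J\subseteq[k]$ of size at most $p$. For uniform signs the $Y_i$ are
independent, and $D_ID_J$ has mean $\mathbf 1_{I=J}\prod_{i\in I}\sigma_i^2$.
So the $(I,J)$ term of $\gamma$ is the error with which $\xi$ fools $D_ID_J$.

Write $Y_i-\mu_i=\frac12\exp(\ii u'_i)+\frac12\exp(-\ii u'_i)-\mu_i$ and expand.
This expresses $D_ID_J$ as a combination of characters $\phi_{\tilde u}(\xi)$
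whose coefficients have total modulus at most $4^p$. Each $\tilde u$ satisfies
$\tilde u_j^2\le z_j$, where $z_j=4u_j^2\,\mathbf 1[h(j)\in I\cup J]$. By
Lemma~\ref{lem:dwise}, the $(I,J)$ term is at most $4^p\sqrt{n\,\Sym_d(z)}$.

Any $d$ hash values are independent, so by Lemma~\ref{lem:load},
\[ \E_h\Sym_d(z)=\Sym_d(\E_hz)\le(4epq^{-4}/d)^d\le q^{-4d}. \]
Hence the $(I,J)$ term has mean at most $4^p\sqrt n\,q^{-2d}\le q^{-58p}$. By
\eqref{eq:params}, the number of pairs $(I,J)$ is at most
$(ek/p)^{2p}\le q^{36p}$.
\end{proof}

\subsection{Combined analysis}

\begin{proof}[Proof of Proposition~\ref{prop:B}]
Lemma~\ref{lem:Blarge} covers $V>q^2L$. Otherwise apply Lemma~\ref{lem:trunc}
for each $h$ and average. By Lemmas~\ref{lem:sym} and~\ref{lem:gamma}, the bound
$k\le q^p$, and concavity,
\[ |\E\mu(u')-\mu(u)|\le q^{-22p}+\sqrt{q^p(q^{-8p}+q^{-22p})}
\le q^{-2p}\le2^{-2L}. \]
In both cases the total error is $O(2^{-2L})\le2^{-L}$.
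\end{proof}

\section{Putting things together}

\subsection{Fooling Fourier shapes}

\begin{proof}[Proof of Theorem~\ref{thm:shapes}]
A function from $\pmo$ to the unit disk is an average of functions into the unit
circle. Each of the latter has the form $\omega\exp(\ii ux)$ with $|\omega|=1$.
So a Fourier shape is an average of unimodular multiples of characters, and it
suffices to fool characters.

Let $\delta=\eps/(C\log n)$ for a large constant $C$, and let
$L=C_1\log(\log(n)/\delta)$. Then $\ell\le L=O(\ell)$ and $2^{-L}\le\delta$.
Starting from $n_0=n$, we chain reductions from $n_i$ to $n_{i+1}$ as follows.
\begin{enumerate}
\item While $n_i\ge2^L$, use Proposition~\ref{prop:A} with error $\delta$.
\item After that, while $n_i\ge C_2L$, use Proposition~\ref{prop:B}.
\item Assign uniformly random signs to the fewer than $C_2L$ remaining
variables.
\end{enumerate}
A step of the first kind multiplies $\log n_i$ by at most $0.99$, so there are
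$O(\log\log n)$ of them. They occur only if $\ell\le\log n$, in which case
$\log\log n=O(\log\log(4+n/\ell))$. A step of the second kind multiplies
$\log(n_i/L)$ by at most $0.99$. So the total number of steps is
$T=O(\log\log(4+n/\ell))$, and the error is at most $T\delta\le\eps$.

The terms $\log(n_i/n_{i+1})$ in the seed-lengths of the first kind add up to at
most $\log n$. All other costs total $O(L(T+1))$. This gives \eqref{eq:seed}.
Steps are taken only when $L\le n$, and each is then computable in time
$\poly(n)$.
\end{proof}

\subsection{From characters to halfspaces}

\begin{lem}\label{lem:cdf}
If a random string $Y\in\pmo^n$ $\delta$-fools characters, then for every
integer $k\ge1$ it fools halfspaces with error
$k^{-1/2}+O((k^3+\log n)\,\delta)$.
\end{lem}

A \emph{dyadic interval} is an interval $[2^i,2^{i+1}]$ with $i\in\mathbb Z$.
We need a weak form of a lemma of Goemans (see \cite{Rad92}), and include its
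proof.

\begin{lem}\label{lem:scales}
Let $A$ be an affine function of at most $k$ variables, where $k\ge1$. The
nonzero values of $|A|$ at $\pm1$ inputs are covered by $O(k^3)$ dyadic
intervals.
\end{lem}

\begin{proof}
Let $F=(k+2)!$. Choose inputs $x^1,x^2,\dots$ for as long as possible, so that
$|A(x^1)|$ is the largest nonzero value and $|A(x^{i+1})|$ is the largest
nonzero value below $|A(x^i)|/F$. Every nonzero value lies in some interval
$[|A(x^i)|/F,|A(x^i)|]$, and each such interval is covered by $O(k^2)$ dyadic
intervals.

It remains to show that at most $k+1$ inputs are chosen. We claim that the
vectors $(x^i,1)$ are linearly independent. Otherwise take a minimal dependent
set. It has at most $k+2$ members. By Cramer's rule it satisfies a relation with
nonzero integer coefficients $c_i$ of modulus at most $(k+1)!$, and then
$\sum c_iA(x^i)=0$. Let $i_0$ be the least index involved. Its term has modulus
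at least $|A(x^{i_0})|$. The other terms total at most
$(k+1)(k+1)!\,|A(x^{i_0})|/F<|A(x^{i_0})|$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cdf}]
The cube is finite, so after a small perturbation we may write the halfspace as
$\{A>0\}$, where $A(x)=\ip wx-\theta$ never vanishes on the cube and all
$w_j\ne0$. Relabel the coordinates so that $|w_1|\ge\dots\ge|w_n|$.

We claim that some family of $O(k^3+\log n)$ dyadic intervals contains $|A(X)|$
with probability at least $1-k^{-1/2}$. For $n\le k$ this follows from
Lemma~\ref{lem:scales}. For $n>k$, put $\tau=|w_k|$ and
$A_0(x)=\sum_{j\le k}w_jx_j-\theta$, and consider three ranges.
\begin{itemize}
\item By Erd\H os's theorem \cite{Erd45}, a randomly signed sum of $k$ numbers
of modulus at least $\tau$ falls in a given open interval of length $2\tau$ with
probability at most $2^{-k}\binom k{\lfloor k/2\rfloor}\le k^{-1/2}$.
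Conditioning on the other coordinates gives $\Pr[|A(X)|<\tau]\le k^{-1/2}$.
\item The range $[\tau,2n\tau]$ is covered by $O(\log n)$ dyadic intervals.
\item If $|A(x)|>2n\tau$, then $|A(x)-A_0(x)|\le n\tau<|A(x)|/2$. So $|A(x)|$ is
within a factor $2$ of a nonzero value of $|A_0|$, and Lemma~\ref{lem:scales}
applies.
\end{itemize}
This proves the claim. Let $J$ be the set of $i$ such that $2^i$ is an endpoint
of an interval in the family.

Let $\Lambda$ be the continuous function that vanishes outside $(1/2,2)$, equals
$1$ at $1$, and is linear on $[1/2,1]$ and on $[1,2]$. The function
$\sum_{i\in J}\Lambda(2^{-i}t)$ takes values in $[0,1]$, vanishes for $t\le0$,
and equals $1$ on every interval of the family. The Fourier transform of
$\Lambda$ is integrable. By Fourier inversion, $Y$ therefore fools each function
$\Lambda(2^{-i}A(x))$ with error $O(\delta)$. Hence
\[ \Pr[A(Y)>0]\ge\sum_{i\in J}\E\Lambda(2^{-i}A(Y))
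\ge\Pr[A(X)>0]-k^{-1/2}-O(|J|\delta). \]
The same argument for $-A$ gives the matching upper bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:half}]
Let $k=\lceil4/\eps^2\rceil$ and $\delta=c\eps/(k^3+\log n)$ for a small
constant $c$. By Lemma~\ref{lem:cdf}, the generator of Theorem~\ref{thm:shapes}
with error $\delta$ fools halfspaces with error $\eps$. Since
$\ell\le\log(\log(n)/\delta)=O(\ell)$, its seed-length is \eqref{eq:seed}.
\end{proof}

\subsection{The leading term is optimal}

The arguments here are standard; we give them for completeness.

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Let $x^1,\dots,x^N$ be the outputs of the generator, where $N=2^r$. Every
$w\ne0$ has $\Pr[\ip wX>0]\ge1/4$. So the generator fails on the halfspace
$\{\ip wx>0\}$ if $w$ is orthogonal to all outputs. Such a $w$ exists if $N<n$.
If $(2n+1)^N<2^n$, then two vectors in $\zo^n$ have the same inner products with
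all outputs, and their difference is such a $w$ in $\{-1,0,1\}^n$. This proves
the first two bounds.

For the third, let $w=\sum_i\pm x^i$ with independent random signs. For each $i$
we have $|\ip w{x^i}|\ge n$ with probability at least $1/2$. Also
$\E\|w\|_2^2=nN$, so $\|w\|_2^2\le4nN$ with probability at least $3/4$. By
averaging, some unit vector has inner product of modulus at least
$\sqrt{n/(4N)}$ with at least a quarter of the outputs. As $2e^{-9/2}+1/8<1/4$,
the tail bound at $t=3$ forces $N\ge n/36$.
\end{proof}

\appendix
\section{Proofs from Section~\ref{sec:prelims}}\label{sec:app}

\begin{proof}[Proof of Lemma~\ref{lem:almost}]
View the string as $n\log Q$ bits. At most $N=(eQn/d)^d$ nontrivial parities of
these bits touch at most $d$ symbols. By \cite{NN93}, from
$O(\log(nN\log(Q)/\gamma))$ bits we can sample a string on which every
nontrivial parity $\chi$ has $|\E\chi|\le\gamma/N$.

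For each nontrivial parity $\chi$ touching at most $d$ symbols, add to this law
a mass $|\E\chi|$, spread uniformly over the strings on which $\chi$ has the
sign opposite to $\E\chi$. This cancels the bias of $\chi$ and affects no other
nontrivial parity. The total added mass is at most $\gamma$. After normalizing
we obtain a $d$-wise independent law within distance $\gamma$ of the original.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:trunc}]
Expand $\prod_iY_i=\sum_ID_I\prod_{j\notin I}\mu_j$, and group the sets of size
at least $p$ according to their $p$ smallest elements. This gives
\[ \prod_iY_i=\sum_{|I|<p}D_I\prod_{j\notin I}\mu_j
+\sum_{i=1}^kH_i\prod_{j>i}Y_j,\qquad
H_i=\sum_{\substack{|I|=p\\ \max I=i}}D_I\prod_{j\in[i]\setminus I}\mu_j. \]
The term $I=\emptyset$ is $\prod_j\mu_j$. The other terms with $|I|<p$
contribute at most $\sum_{0<|I|<p}|\E D_I|\le\gamma$ to the expectation. The
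last sum contributes at most $\sum_i\E|H_i|\le(k\sum_i\E|H_i|^2)^{1/2}$, and
\[ \sum_i\E|H_i|^2\le\sum_{|I|=|J|=p}\big|\E[D_I\overline{D_J}]\big|
\le\Sym_p(\sigma_1^2,\dots,\sigma_k^2)+\gamma.\qedhere \]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dwise}]
Apply Lemma~\ref{lem:trunc} with $p=d$, $Y_j=\exp(\ii u_j\xi_j)$,
$\mu_j=\cos u_j$ and $\sigma_j^2=\sin^2u_j\le u_j^2$. Here
$Y_j-\mu_j=\ii\xi_j\sin u_j$, so $2d$-wise independence gives $\gamma=0$.
\end{proof}

\end{document}
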